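\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\lit}{\mathfrak{t}}
\newcommand{\liz}{\mathfrak{z}}
\newcommand{\lic}{\mathfrak{c}}
\newcommand{\lis}{\mathfrak{s}}
\newcommand{\lih}{\mathfrak{h}}
\newcommand{\dg}{\check{\mathfrak{g}}}
\newcommand{\db}{\check{\mathfrak{b}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
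\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{A structure theorem for the intersection cohomology of
representation spaces of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\pi$ be the fundamental group of a compact Riemann surface $\Sigma$
of genus $g\ge2$, let $G$ be a compact connected semisimple Lie group of
rank $r$ with Weyl group $W$, and let $X$ be a connected component of
$$\Hom(\pi,G)/G.$$
For simply connected $G$, Y.-H. Kiem \cite{kiem} showed that $IH^*(X)$ is
the subspace of $H^*_G(\Hom(\pi,G))$ defined by a truncation condition for
each type of stabilizer. He evaluated this subspace for $G=SU(2)$, in the
form $\bigoplus_l Prim_l\otimes E_{g-l}$. Our aim is to evaluate it for
every $G$ and every $X$. We prove that, as a graded module over the
mapping class group,
\begin{gather*}
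IH^{*+\dim_\cc X}(X)\cong\bigoplus_{g\ge\ell_1\ge\cdots\ge\ell_r\ge0}
Prim_\ell\otimes E_{g-\ell},\\
E_\beta=H^r\bigl(\hat Y,\Omega_\beta\otimes\cL(-F)\bigr)^W,
\end{gather*}
and we give a closed formula for the Poincar\'e polynomial of each
$E_\beta$ (Theorems \ref{char}, \ref{mult} and \ref{main}). Here
$Prim_\ell$ is the irreducible $Sp_{2g}$ module whose Young diagram has
columns of lengths $\ell_i$, and $g-\ell=(g-\ell_r,\dots,g-\ell_1)$ is
regarded as a highest weight for $Sp_{2r}$. The projective variety
$\hat Y$ has dimension $2r$ and is built from the Langlands dual group. It
carries a divisor $F$, a line bundle $\cL$ and a symplectic bundle
$\Omega$ of rank $2r$, with associated bundles $\Omega_\beta$. None of
these depends on the genus.

The intersection Betti numbers were found by F. Kirwan \cite{kir} for
bundles of rank two, and by Mozgovoy--Reineke \cite{MR} and S. Meinhardt
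\cite{Me} for vector bundles of any rank; see also \cite{FST}. For general
$G$, the closest earlier result is the cohomological integrality theorem
of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u{a}durariu \cite{BDIKP}.
It yields a recursion in which the intersection cohomology for Levi
subgroups enters together with Weyl group actions. Closed formulas for
general $G$ were available for the equivariant cohomology, by
Laumon--Rapoport \cite{LR} and, for Hodge numbers, Liu--Schaffhauser
\cite{LS}. In \S2 we run the argument of \cite{LR} with Weyl group traces.
In \S3 we put the theorem of \cite{BDIKP} into a canonical form and deduce
that at most $r$ truncation conditions cut out $IH^*(X)$. In \S4 we solve
the recursion.

The spaces $E_\beta$ are identified in \S5 and \S6. Rozansky and Witten
\cite{RW} attach to a compact holomorphic symplectic manifold the
cohomology of $(\wedge^*\Omega^1)^{\otimes g}$. H. Nakajima \cite{Nak}
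discusses the comparison of this space, for a Coulomb branch, with the
cohomology of moduli of flat connections, and the difficulty caused by
noncompactness. The Coulomb branch in our case is the universal
centralizer of the dual group \cite{BFM,Te3}, which A. B\u{a}libanu
\cite{Bal} compactified along the fibers. In \S5 we prove a preparatory
statement on her variety, by residues and Hecke operators. In \S6 we
compactify the base as well, and show that vanishing at infinity is
exactly the truncation. The base is modelled on the closure of a linear
space in a product of lines \cite{ArB}, which Crowley and Proudfoot have
used to describe zonotopal algebras. The gluing imitates Grojnowski's
construction of equivariant elliptic cohomology.

Examples, including $Sp(2)$ and $G_2$, are in \S7. We do not obtain
monomial bases of the $E_\beta$ such as \cite{kiem} has for $SU(2)$, and
we do not study the intersection pairing.

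Semisimplicity is no restriction. For any compact connected $G$, the
intersection cohomology of a component is that of the corresponding
component for the adjoint group, tensored with $H^*((G/[G,G])^{2g})$; see
the end of \S3.

Coefficients are complex throughout, and the perversity is the middle one.

\section{Levi subgroups}
This section fixes notation and computes the characters of the equivariant
cohomology groups attached to Levi subgroups.

Let $T$ be a maximal torus and $\lit$ its complexified Lie algebra, with
an invariant inner product. Let $\Phi\supset\Phi^+$ be the roots and the
positive roots, $\alpha_1,\dots,\alpha_r$ the simple roots and $Q^\vee$
the coroot lattice. For $\nu\in\lit$ we write $\nu=\sum\nu_i\alpha_i^\vee$.
The component $X$ is labelled by a class $c\in\pi_1(G)$. Let $\xi$ be the
cocharacter representing $c$ with
$$0<\xi_i\le1\qquad(i=1,\dots,r).$$

A \emph{Levi subgroup} will mean the centralizer $L$ of a subtorus of $T$.
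It has roots $\Phi_L$, Weyl group $W_L$ and infinitesimal center
$\liz_L\subset\lit$. Let $\delta_L$ be the product and $2\rho_L$ the sum
of its positive roots, and put
$$\lic_L=\lit/W_L,\qquad e_L=(\delta_G/\delta_L)^{g-1}\in\cc[\lic_L],
\qquad h_L=(g-1)|\Phi^+\setminus\Phi_L|.$$
For the standard Levi subgroup $L_I$, $I\subset\{1,\dots,r\}$, we use the
subscript $I$.

Let $\Bun_L$ be the stack of $L_\cc$ bundles on $\Sigma$. We only consider
its components lying over $c$. Such a component $\Bun_L^\nu$ is determined
by its slope $\nu$, the projection to $\liz_L$ of a cocharacter
representing it. The slopes for $L_I$ are the $\nu\in\liz_I$ with
$\nu_j\in\xi_j+\zz$ for $j\notin I$. Call $L$ \emph{admissible} if $0$ is
a slope. Thus $L_K$ is admissible if and only if $\xi_j=1$ for all
$j\notin K$. For admissible $L$, let $\mathcal M_L\subset\Bun_L^0$ be the
semistable locus and $X_L$ its moduli space, which is a component of
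$\Hom(\pi,L)/L$ \cite{Ram}. Then
$$S_L=H^*(\mathcal M_L)$$
is the $L$ equivariant cohomology of the corresponding component of
$\Hom(\pi,L)$. For other $L$ we put $S_L=0$ and $X_L=\emptyset$.

We use two facts from \cite{AB}, \S2, \S10, \S13 (see also \cite{Te1}).

(A) Let $a_1,\dots,a_r$ be homogeneous generators of $\cc[\lic_L]$ of
degrees $m_k$, the nonlinear ones being constant along $\liz_L$. Write the
corresponding characteristic classes of the universal bundle as
$a_k+\sum_{l=1}^{2g}b_k^l\epsilon_l+f_k[\Sigma]$, where $\epsilon_l$ is a
symplectic basis of $H^1(\Sigma)$. Then $H^*(\Bun^\nu_L)$ is freely
generated by the $a_k$, the $b_k^l$, and the $f_k$ with $m_k>1$.

For $L=T$ we call the generators $u_j,\theta_j^l$. By Taylor expansion,
restriction to $\Bun_T^\mu$ sends $a_k$ to $a_k(u)$ and
\begin{equation}\label{subst}
b_k^l\mapsto\sum_j\partial_ja_k\,\theta_j^l,\qquad
f_k\mapsto da_k(\mu)-\sum_{l\le g}\sum_{i,j}
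\partial_i\partial_ja_k\,\theta_i^l\theta_j^{l+g}.
\end{equation}
We normalize so that $\det(\partial_ja_k)=\delta_L$. As this is nonzero, a
class is determined by its restrictions to all the $\Bun_T^\mu$.

(B) The Harder--Narasimhan strata of $\Bun_I^\eta$ are indexed by pairs
$(J,\nu)$, where $J\subset I$ and $\nu$ is a slope for $L_J$ with
$\nu_j=\eta_j$ for $j\notin I$ and $\alpha_j(\nu)>0$ for
$j\in I\setminus J$. The stratum has the cohomology of the semistable locus
of $\Bun_J^\nu$ and complex codimension $h_J-h_I+2\rho_I(\nu)$. The Euler
class of its normal bundle is not a zero divisor.

In particular the classes in (A) generate the cohomology of the semistable
locus. Hence the isogeny from $L$ to the product $L_{ad}\times L_{ab}$ of
its adjoint group and its abelianization induces isomorphisms on the
cohomology of $\Bun_L^\nu$ and of its semistable locus.

The mapping class group fixes $a_k,f_k$ and acts on the $b_k^l$ through
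$Sp_{2g}$. To keep track of this action we give $\Sigma$ a very general
complex structure. The Hodge group of $H^1(\Sigma)$ is then $Sp_{2g}$, it
acts on the generators in the same way, and it commutes with all morphisms
of Hodge structures. Fix $\gamma\in Sp_{2g}$. For a graded module $A$ with
a commuting operator $w$, put
$\ch(w|A)=\sum t^i\,\mathrm{tr}(w\gamma|A^i)$ and $\ch A=\ch(1|A)$.

Let $L_K$ be admissible and let $N_K$ be the group of $w\in W$ which
permute $\{\alpha_j\,|\,j\in K\}$. Take $w\in N_K$ and a $w$ stable subset
$I\subset K$. Choose the generators $a_k$ for $L_I$ to be eigenvectors of
$w$, with eigenvalues $\zeta_k$. Since $w$ fixes $c$, the number $\xi_j$
has a constant value $\xi_O$ on each $w$ orbit $O\subset K\setminus I$. Put
$n_O=\sum_{j\in O}(2\rho_K-2\rho_I)(\alpha_j^\vee)$ and
\begin{gather*}
A_I(w)=\prod_{k=1}^r\det(1+\zeta_kt^{2m_k-1}\gamma),\\
C_{I,K}(w)=\prod_{k=1}^r\frac1{1-\zeta_kt^{2m_k}}
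\prod_{m_k>1}\frac1{1-\zeta_kt^{2m_k-2}}
\prod_{O\subset K\setminus I}\frac{t^{2n_O\xi_O}}{t^{2n_O}-1}.
\end{gather*}
By (A) and the geometric series, $\sum_It^{2(h_I-h_K)}A_I(w)C_{I,K}(w)$
equals
$$\sum_I(-1)^{|(K\setminus I)/w|}\sum_\eta
t^{2(h_I-h_K+2\rho_K(\eta))}\ch\bigl(w|H^*(\Bun_I^\eta)\bigr),$$
where $\eta$ runs over the $w$ fixed slopes with $\eta_j>0$ on
$K\setminus I$ and $\eta_j=0$ off $K$. Expand each term by (B). Only
$w$ stable strata $(J,\nu)$ contribute. Their Thom classes are fixed by
$w$, and the exponents add up to $2(h_J-h_K+2\rho_K(\nu))$, whatever $I$ is.
Put
$$P=\{j\in K\setminus J\,|\,\alpha_j(\nu)>0\},\qquad
P'=\{j\in K\setminus J\,|\,\nu_j\le0\}.$$
The pair $(J,\nu)$ occurs for those $I$ with
$P'\subset I\setminus J\subset P$, so its total coefficient is zero unless
$P=P'$. In that case $(\nu,\nu)=\sum\nu_j(\alpha_j^\vee,\nu)\le0$, which
forces $\nu=0$ and $J=K$. This is Langlands' lemma, and we obtain the
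following extension of the formula of \cite{LR}.

\begin{proposition}\label{lr}
For admissible $L_K$ and $w\in N_K$,
$$\ch(w|S_K)=\sum_{I\subset K,\ wI=I}t^{2(h_I-h_K)}A_I(w)C_{I,K}(w).$$
\end{proposition}

\section{Truncation along Levi subgroups}
In this section we locate $IH^*(X)$ inside $S_G$ by restricting to Levi
subgroups.

For admissible $L\subset M$ the natural map $j:X_L\to X_M$ is finite, and
$X_L$ has complex dimension $n_L=(g-1)\dim L+\dim\liz_L$. Let $IC_L$ be the
intersection complex of $X_L$, normalized to equal $\cc$ on the stable
locus, so that it lies in perverse degree $n_L$. Let $\cK_M$ be the derived
direct image of $\cc$ under $\mathcal M_M\to X_M$. Near a polystable bundle
$P$ with automorphism group $A$, Luna's theorem identifies this map with
\begin{equation}\label{luna}
[H^1(\Sigma,\mathrm{ad}P)/A]\to H^1(\Sigma,\mathrm{ad}P)\git A.
\end{equation}
So the stalk of $\cK_M$ is $H^*(BA)$, and comparison of stalks shows that
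$\cK_M$ is also the direct image from the Borel construction of
$\Hom(\pi,M)$. We quote the cohomological integrality theorem, with linear
functions in degree 2.

\begin{theorem}\label{int}{\rm(\cite{BDIKP}, \S1.1 and \S1.2)}
There is an isomorphism
$$\cK_M\cong\bigoplus_L\bigl(j_*IC_L\otimes\cc[\liz_L]\otimes
\mathrm{sgn}_L\bigr)^{N_M(L)/L}[-2(h_L-h_M)],$$
where $L$ runs over the admissible Levi subgroups of $M$ up to conjugacy in
$M$ and $\mathrm{sgn}_L$ is a sign character of $N_M(L)/L$.
\end{theorem}

As in \cite{BDIKP}, the complexes and morphisms below come from mixed Hodge
modules, so the induced maps respect the $Sp_{2g}$ actions. The lowest
perverse cohomology of $\cK_M$ is $IC_M$, in degree $n_M$. Hence a unique
morphism $IC_M\to\cK_M$ extends the unit map on the stable locus. It gives
a canonical embedding $IH^*(X_M)\subset S_M$, equivariant for the mapping
class group.

Two kinds of operators act on $\cK_M$. The ring $\cc[\lic_M]$ acts through
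the classes $a_k$. Also, if $Z$ is the connected center of $M_\cc$, then
$BZ$ acts on $\mathcal M_M$ over $X_M$, and slant product with
$z\in\liz_M=H_2(BZ)$ gives $\partial_z:\cK_M\to\cK_M[-2]$. On cohomology,
$\partial_z$ is the derivation which differentiates the $a_k$ along $z$ and
kills the other generators. Thus
$$S_M=S'_M\otimes\cc[\liz_M],\qquad S'_M=\bigcap_z\ker\partial_z.$$
Both kinds of operators commute with the restrictions $\cK_M\to j_*\cK_L$.

Give $S_M$ the perverse filtration, indexed so that
$\gr^iS_M=\bigoplus_kH^i(X_M,\pH^k\cK_M)$. With this indexing it is finite,
and it is preserved by the above operators and by restriction. Looking at
the stable locus, we see that the part of $\pH^*\cK_L$ with full support is
canonically $IC_L\otimes\cc[\liz_L]$. Restriction followed by projection
therefore gives
\begin{equation}\label{res}
\pH^*\cK_M\to\bigl(j_*IC_L\otimes\cc[\liz_L]\bigr)^{N_M(L)/L}.
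\end{equation}
This kills all summands except the part $\mathcal A_L$ with strict support
$j(X_L)$. We claim that it maps $\mathcal A_L$ isomorphically onto the
multiples of $e_L/e_M$. It suffices to check this at a general point of
$j(X_L)$.

Such a point comes from a general stable $L_\cc$ bundle $P$. Decompose the
Lie algebra of $M_\cc$ into weight spaces $\mathfrak m_\chi$ for $\liz_L$.
The bundles $P(\mathfrak m_\chi)$ are polystable of degree zero. For
$\chi\neq0$ they have no sections, as one sees by twisting $P$ with a
general central bundle of degree zero. Hence the group $A$ in (\ref{luna})
has Lie algebra $\liz_L$, and
$\dim H^1(P(\mathfrak m_\chi))=(g-1)\dim\mathfrak m_\chi$ for $\chi\ne0$. In
particular nonconjugate $L$ give different supports, and the stalk of
$\cK_M$ embeds in $\cc[\liz_L]$. So (\ref{res}) is injective on
$\mathcal A_L$.

Realize $\mathcal A_L$ as a summand of $\cK_M$. A polynomial in its stalk
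vanishes as a cohomology class over the complement of $j(X_L)$. Fix a weight
$\chi\ne0$. In $H^1(\Sigma,\mathrm{ad}P)$, the positive and the negative
multiples of $\chi$ give two subspaces of the same dimension $m$. The
product of small spheres in these subspaces lies over the complement of
$j(X_L)$, since the orbit closures of its points contain no point fixed by
$\liz_L$. By the Gysin sequences, the kernel of the map from $\cc[\liz_L]$
to the equivariant cohomology of this product is $(\chi^m)$. So our
polynomial is divisible by each $\chi^m$, and hence by their product over
the lines $\cc\chi$, which is $e_L/e_M$ up to a scalar.

Finally, $N_M(L)/L$ acts faithfully on $\liz_L$, hence generically freely on
$X_L$. So the generic ranks of invariants do not depend on sign characters.
By Theorem \ref{int}, the two sides in our claim have the same rank in each
degree, and the claim follows.

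It follows too that $e_M$ is not a zero divisor in $S_M$. We transport the
filtration and the operators $\partial_z$ from $S_M$ to $e_MS_M$, and put
$$B_L=IH^*(X_L)\otimes e_L\cc[\liz_L].$$

\begin{proposition}\label{can}
Restriction induces isomorphisms of $\cc[\lic_M]$ modules
$$\gr(e_MS_M)\cong\Bigl(\bigoplus_{L\subset M}B_L\Bigr)^{W_M},$$
compatible with $Sp_{2g}$ and with conjugation by $W$. After division by
$e_M$ they commute with $\partial_z$ for $z\in\liz_M$.
\end{proposition}

We record a consequence. Let $L\subset M$. On the open set
$\delta_M/\delta_L\neq0$ of $\lit$, the modules $B_{L'}$ with $L'\subset M$
and $L'\not\subset L$ vanish, and all stabilizers in $W_M$ lie in $W_L$.
Therefore
\begin{equation}\label{loc}
S_M\otimes_{\cc[\lic_M]}\cc[\lic_L]\to S_L
\ \text{ is a filtered isomorphism where }\delta_M/\delta_L\ne0.
\end{equation}

Now let $V\subset S_G$ consist of the $x$ with
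$\partial_z^{h_M}(x|_{\mathcal M_M})=0$ for every admissible maximal proper
Levi subgroup $M$, where $z$ spans $\liz_M$. The complex $j_*\cK_M[-2h_M]$
lies in perverse degrees at least $n_M+2h_M=n_G+1$, so it receives no
nonzero map from $IC_G$. Thus $IH^*(X)\subset V$. Conversely, let $x\in V$,
let $L\neq G$ be admissible, and choose a maximal $M\supset L$. The $B_L$
component of the leading term of $x$ has degree less than $h_M$ along
$\liz_M$. But it is a multiple of $e_L$, which has degree exactly $h_M$
along $\liz_M$. So it is zero. Hence $\gr V\subset B_G$ and
$\dim V\le\dim IH^*(X)$. Conjugate subgroups give the same condition, so we
have proved the following.

\begin{theorem}\label{trunc}
A class in $S_G$ belongs to $IH^*(X)$ if and only if, for each of the at
most $r$ admissible maximal proper standard Levi subgroups $M$, its
restriction to $S'_M\otimes\cc[\liz_M]$ has degree less than $h_M$ in the
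coordinate on the line $\liz_M$.
\end{theorem}

Theorem \ref{int}, and with it the canonical embedding, holds for every
compact connected group $G$. A component for $G_{ad}\times G_{ab}$ is the
quotient of a component for $G$ by a finite group of central twists. This
group fixes the generators (A), so it acts trivially on intersection
cohomology. This justifies the reduction made in the introduction.

\section{The character formula}
We now invert Proposition \ref{can}. For $w\in W$, define a M\"obius
function on the $w$ stable Levi subgroups by
$$\mob_w(G)=1,\qquad\sum_{M\supset L,\ wM=M}\mob_w(M)=0\quad(L\ne G).$$
The number $\mob_w(M)$ depends only on the coset $wW_M$. By Proposition
\ref{can}, $\ch(w|e_MS_M)$ is the average over $v\in wW_M$ of
$\sum_{L\subset M,\,vL=L}\ch(v|B_L)$. Hence
\begin{align*}
\sum_M\sum_{wM=M}\mob_w(M)\ch(w|e_MS_M)
&=\sum_{v\in W}\sum_{vL=L}\ch(v|B_L)\sum_{M\supset L,\ vM=M}\mob_v(M)\\
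&=|W|\ch IH^*(X).
\end{align*}
Each $M$ is conjugate to some $L_K$, whose stabilizer in $W$ is
$W_K\rtimes N_K$. The group $W_K$ acts trivially on $e_KS_K$, and
$w\in N_K$ multiplies $e_K$ by $\det(w)^{g-1}$. Inserting Proposition
\ref{lr}, we get a formula which involves only the root system and $\xi$.

\begin{theorem}\label{char}
The graded trace of $\gamma\in Sp_{2g}$ on $IH^*(X)$ is
$$\sum_K\frac1{|N_K|}\sum_{w\in N_K}\mob_w(L_K)\det(w)^{g-1}
\sum_{I\subset K,\ wI=I}t^{2h_I}A_I(w)C_{I,K}(w),$$
where $L_K$ runs over the admissible standard Levi subgroups up to
conjugacy. For $\gamma=1$ this is the intersection Poincar\'e polynomial.
\end{theorem}

To separate the irreducible modules we use skew Howe duality \cite{Howe}.
If $U$ is a symplectic vector space of dimension $2r$, and $U_\beta$ is the
irreducible $Sp(U)$ module of highest weight $\beta$, then
\begin{equation}\label{howe}
(\wedge^*U)^{\otimes g}\cong\bigoplus_{g\ge\ell_1\ge\cdots\ge\ell_r\ge0}
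Prim_\ell\otimes U_{g-\ell},
\end{equation}
where $\bigotimes_l\wedge^{k_l}U$ has weight $(k_1-r,\dots,k_g-r)$ for
$Sp_{2g}$. Writing $\chi_\beta$ for the character of $U_\beta$, this says
$$\prod_k\det(1+z_k\gamma)=(z_1\cdots z_r)^g\sum_\ell
\mathrm{tr}(\gamma|Prim_\ell)\,\chi_{g-\ell}(z_1,\dots,z_r).$$
Apply this to $A_I(w)$, with $z_k=\zeta_kt^{2m_k-1}$. We have
$\sum(2m_k-1)=\dim L_I$, and $\prod\zeta_k=\det w$ because $w$ fixes the
Jacobian $\delta_I$. Since $2h_I+g\dim L_I=n_G+\dim L_I$, the genus drops
out.

\begin{theorem}\label{mult}
Only the modules $Prim_\ell$ of (\ref{howe}) occur in $IH^*(X)$. The
multiplicity of $Prim_\ell$ in $IH^{n_G+i}(X)$ is the coefficient of $t^i$
in $P_{g-\ell}(t)$, where
\begin{multline*}
P_\beta(t)=\sum_K\frac1{|N_K|}\sum_{w\in N_K}\mob_w(L_K)\det(w)\\
\times\sum_{I\subset K,\ wI=I}t^{\dim L_I}C_{I,K}(w)\,
\chi_\beta(\zeta_1t^{2m_1-1},\dots,\zeta_rt^{2m_r-1})
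\end{multline*}
is independent of $g$.
\end{theorem}

\section{Residues on the dual group}
This section prepares for the construction of $\hat Y$. We describe its
part over the affine base, and express the classes of $S_G$ as residues
there.

Let $\dg$ be the dual Lie algebra, with roots $\alpha^\vee$ and Cartan
subalgebra $\lit^*\cong\lit$. Let $\check G$ be its adjoint group,
$\tilde G$ the universal cover of $\check G$, and $\check B=\check T\check N$
the Borel subgroup. Let $\mathsf f=\sum\mathsf f_i$, with $\mathsf f_i$ a
root vector for $-\alpha_i^\vee$. Kostant's slice
$\lis\subset\mathsf f+\db$ \cite{Kos} has the following properties:
$\lis\cong\lic_G$; $\check N\times\lis\cong\mathsf f+\db$; and
$\check G\times\lis\to\dg$ is smooth, with image the regular elements. The
centralizers in $\check G$ form a smooth affine group scheme $\cJ\to\lis$
with connected abelian fibers. The gradients $\nabla a_k$ are a basis of its
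Lie algebra, so $\exp\sum p_k\nabla a_k$ defines local analytic coordinates
$(a,p)$ on $\cJ$. Following \cite{Bal}, put
$$\lih=\db\oplus\bigoplus\cc\mathsf f_i,\qquad
Y=\{(s,h\check B)\in\lis\times\check G/\check B\,|\,
\mathrm{Ad}(h^{-1})s\in\lih\}.$$

For a weight $\lambda$ of $\tilde G$, let $\cO(\lambda)$ be the line bundle
whose sections satisfy $\varphi(s,hb)=\lambda(b)\varphi(s,h)$. The
$\mathsf f_i$ component of $\mathrm{Ad}(h^{-1})s$ is a section of
$\cO(\alpha_i^\vee)$; call its zero locus $D_i$. By Kostant's results, $Y$
is smooth of dimension $2r$, the divisor $D=\sum D_i$ has normal crossings,
and $Y\setminus D=\cJ$. Adjunction gives $\omega_Y=\cO(-D)$. Define
$$\Omega=\Omega^1_Y(\log D),\qquad\cL=\cO(-\xi),\qquad
\cF=(\wedge^*\Omega)^{\otimes g}\otimes\cL.$$
Taking $h$ in the centralizer of $s$, we regard sections of $\cO(\lambda)$
as functions on the cover of $\cJ$ defined by $\tilde G$. They are the
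functions of central character $\lambda$ and of order at least $-\lambda_i$
along each $D_i$. In particular, $\cL$ consists of the functions of central
character $-\xi$ which tend to zero along $D$.

Let $\tau_i$ be the matrix coefficient from the highest to the lowest weight
vector in the $i$th fundamental representation of $\tilde G$, and let
$\Theta_i\subset Y$ be its zero locus. Put
$\tau^\lambda=\prod\tau_i^{\alpha_i(\lambda)}$. We recall Peterson's
description of the Bruhat cells. If $(s,nw\check B)\in Y$ with
$n\in\check N$, then $\mathrm{Ad}(n^{-1})s\in(\mathsf f+\db)\cap w\lih$. So
$w^{-1}w_0$ sends each simple root to a positive root or to minus a simple
root. Such an element is the longest element $w_I$ of some $W_I$, so
$w=w_0w_I$. On this cell $\tau_i$ vanishes exactly when $i\in I$. In that
case $w\alpha_i^\vee$ is simple, so the cell misses $D_i$. Thus
$$D_i\cap\Theta_i=\emptyset,\qquad
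\textstyle\bigcap_i\Theta_i=\text{the identity section of }\cJ.$$
The open cell $Y\setminus\bigcup\Theta_i$ is the affine space
$(\mathsf f+\db)\cap w_0\lih$. Its coordinates are the Cartan components
$x_j$ and the functions $q_j=\tau^{-\alpha_j^\vee}$, and there
$D_j=\{q_j=0\}$.

Tensor together the $r$ Mayer--Vietoris resolutions
$$\cO(*D_i)\oplus\cO(*\Theta_i)\to\cO(*(D_i+\Theta_i))$$
of $\cO$. Every term of the product comes from an affine open set, because
$\bigcup_{i\in I}D_i\cup\bigcup_{j\notin I}\Theta_j$ supports an ample
divisor: add the sum of the positive coroots of $L_I$ to large multiples of
the fundamental weights indexed by $j\notin I$. So quasicoherent sheaves on
$Y$ have no cohomology above degree $r$, and those on $D_i$ have none above
degree $r-1$. Hence the fibers of $Y$ and of $D$ over $\lis$ have dimensions
$r$ and $r-1$. Moreover, let $Y^\circ=Y\setminus\bigcup(D_i\cup\Theta_i)$.
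Dividing $\Gamma(Y^\circ,\cF)$ by the sections with no pole on one of the
$\Theta_i$ gives the local cohomology $H^r_{id}(\cF)$ along the identity
section. Dividing further by the sections with no pole on one of the $D_i$
gives $H^r(Y,\cF)$.

Write $d_l$ for the differential placed in the $l$th tensor factor. Then
$\Gamma(Y^\circ,\cF)$ has the basis $\tau^{-\eta}\phi$, where
$\eta\in\xi+Q^\vee$ and $\phi$ is a monomial in $x_j$, $d_lx_j$,
$d_l\log q_j$. Those with $\eta_i>0$ span the sections with no pole on $D_i$.

For regular $u\in\lit$, conjugating $s$ to $u$ identifies the fiber of $\cJ$
with $\check T$. We call the coordinate on this torus $y$, so that
$v=\log y=\sum p_k\,da_k(u)$. A Cartan subalgebra meets $\db^\perp$
trivially, so $Y$ is smooth over these points of $\lis$ and $D$ has relative
normal crossings. The fiber $Y_u$ is thus a smooth toric variety with
boundary $D\cap Y_u$, and $du_j,dv_j$ is a frame of $\Omega$ along it. Since
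$Y_u$ contains all torus fixed points of the flag variety, each character
$y^\mu$ is a multiple of an extremal Pl\"ucker coordinate. So it is a
section of $\cO(\mu^+)$, where $\mu^+$ is the dominant conjugate of $\mu$,
and the polytope of an ample $\cO(\lambda)$ is the convex hull of
$W\lambda$. The form $\sum dv_j\wedge du_j=\sum dp_k\wedge da_k$ is a
nondegenerate logarithmic form along these fibers and on $\cJ$. The
remaining locus has codimension two, so $\Omega$ is a symplectic bundle.

Let $\rho=\rho_G$, viewed as a cocharacter of $\check T$. The action of
$\cc^*$ by $z\,\mathrm{Ad}\rho(z)$ on $\lis$ and by $\rho(z)$ on flags gives
$a_k$, $p_k$, $x_j$, $\tau^{-\eta}$ the weights $m_k$, $1-m_k$, $1$,
$2\sum\eta_j$. We assign to a $k$-form of weight $i$ in $\cF$ the degree
\begin{equation}\label{deg}
2i-k+n_G+r.
\end{equation}

Now let $R$ be the cohomology ring (A) of $\Bun_G^0$. Define
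$\Xi:H^r_{id}(\cF)\to R$ by
$$\Xi(\sigma)=\Res_{p=0}\int\exp\Bigl(\sum_kp_kf_k-
\sum_{k,\,l\le g}d_lp_k\,b_k^{l+g}\Bigr)\,\sigma\,dp_1\cdots dp_r.$$
Here we replace $d_la_k$ by $b_k^l$ in $\sigma$, the symbol $\int$ takes the
coefficient of the product of all $d_lp_k$, and $\Res$ is the Grothendieck
residue. The map $\Xi$ sends $p_k^{-n-1}$ to $f_k^n/n!$, and a monomial in
the $d_lp_k$ to plus or minus the complementary monomial in the $b_k^{l+g}$.
So it is a $\cc[\lic_G]$ linear bijection, and it preserves degrees by
(\ref{deg}). Under (\ref{subst}) the exponent becomes
$v(\mu)-\sum d_lv_j\,\theta_j^{l+g}$. The changes of even and odd variables
contribute $\delta_G^{-1}$ and $\delta_G^g$. Hence, with
$d_lu_j=\theta_j^l$,
\begin{equation}\label{torus}
\Xi(\sigma)|_{\Bun_T^\mu}=\delta_G^{g-1}\Res_{v=0}\int y^\mu
\exp\Bigl(-\sum_{j,\,l\le g}d_lv_j\,\theta_j^{l+g}\Bigr)\,\sigma\,
dv_1\cdots dv_r.
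\end{equation}

Our first task is to prove that
\begin{equation}\label{rel}
\Xi(\tau^{-\eta}\phi)\text{ vanishes on the union of the strata }(J,\nu)
\text{ with }\nu_i<\eta_i.
\end{equation}
This union is open. Indeed, if $V_i$ is a representation of $G$ whose
highest weight is $N$ times the $i$th fundamental weight, then $N\nu_i$ is
the largest Harder--Narasimhan slope of the associated vector bundle
(\cite{AB}, \S10). We proceed in four steps.

\emph{Step 1. The class $\Xi(\tau^{-\eta}\phi)$ vanishes on $\Bun_T^\mu$ if
$\mu^+_j<\eta_j$ for some $j$.} The coefficients of the integrand in
(\ref{torus}) are algebraic top forms on $Y_u\cap Y^\circ$. They have no
pole on $D_j$, since $y^\mu\tau^{-\eta}$ vanishes there and cancels the
logarithmic pole. By the above resolution their classes in
$H^r(Y_u,\omega_{Y_u})$ are zero. The residue is the trace of this class.

\emph{Step 2. There is a constant $C$ such that a class on $\Bun_L^\nu$
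vanishes on the semistable locus, provided it vanishes on all $\Bun_T^\mu$
over this component with $|\mu-\nu|\le C$.} We use induction on the
semisimple rank. By the product decomposition in \S2 we may take $L$
adjoint, so there are finitely many components and $\nu=0$. By induction and
Theorem \ref{trunc}, the restriction of the class to the semistable locus
lies in $IH^*(X_L)$. So it is zero if its degree exceeds $2n_L$. In lower
degrees, (\ref{subst}) gives a polynomial in $\mu$ of bounded degree. For
large $C$ this polynomial vanishes identically, and the class itself is
zero.

\emph{Step 3. Fix a strictly dominant $\lambda\in Q^\vee$. Then (\ref{rel})
holds for $\eta'=\eta+m\lambda$ when $m$ is large.} The class has degree
$4\sum\eta'_j$ plus a constant, and the stratum $(J,\nu)$ has real
codimension at least $4\sum\nu_j$. By (B) and the Gysin sequences, it is
enough to prove vanishing on each stratum with $\nu_i<\eta_i'$ and
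$\sum\nu_j\le\sum\eta'_j+C_1$, for a constant $C_1$. Steps 1 and 2 give a
constant $C_2$ such that the class vanishes on every stratum with
$\nu_j<\eta'_j-C_2$ for some $j$. The remaining $\nu$ lie within a bounded
distance of $\eta'$, so they are regular for large $m$. Then $J=\emptyset$,
and Step 1 applies with $\mu=\nu$.

\emph{Step 4. If (\ref{rel}) holds for $\eta+\lambda$, it holds for $\eta$.}
Let $Gr$ be the neutral component of the affine Grassmannian of $G_\cc$. By
\cite{BFM,YZ}, $H_*^G(Gr)\cong\cc[\cJ]$, and after localization the class of
the $T$ fixed point $\kappa\in Q^\vee$ corresponds to $y^\kappa$. Being a
matrix coefficient, $\tau^\lambda$ is a sum $\sum c_\kappa(u)y^\kappa$ over
$\kappa$ in the convex hull of $W\lambda$. These $\kappa$ are the fixed
points of a Schubert variety $Gr^\lambda$. Since $H^T_*(Gr,Gr^\lambda)$ is
free, $\tau^\lambda$ comes from $H_*^G(Gr^\lambda)$.

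Consider the bundle over $\Bun_G^0$ with fiber $Gr^\lambda$ which
parametrizes modifications $P'$ of $P$ at a base point $o$. Here the fixed
point $\kappa$ twists a $T_\cc$ bundle by $\kappa\cdot o$. Pulling back by
$P'$ and integrating over the fiber against $\tau^\lambda$ defines an
operator $\mathsf H$ on $R$. By localization,
$$(\mathsf Hx)|_{\Bun_T^\mu}=\sum_\kappa c_\kappa(u)\,
x|_{\Bun_T^{\mu+\kappa}},$$
so $\mathsf H\,\Xi(\sigma)=\Xi(\tau^\lambda\sigma)$ by (\ref{torus}). Now
$P'(V_i)\subset P(V_i)(N\lambda_i\,o)$, whence
$\nu_i(P')\le\nu_i(P)+\lambda_i$. So if $x$ vanishes on
$\{\nu_i<\eta_i+\lambda_i\}$, then $\mathsf Hx$ vanishes on
$\{\nu_i<\eta_i\}$. This completes the proof of (\ref{rel}).

Taking $\eta_i>0$, we see that $\Xi$ induces a surjection
$H^r(Y,\cF)\to S_G$. To prove injectivity we compare dimensions. Suppose
$\cc^*$ acts through a cocharacter of $\check G$, combined with scaling of
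the slice by $z^k$. The subvariety $Y$ is cut out transversally by a section
of the bundle with fiber $\dg/\lih$, and the $D_i$ by the summands of
$\lih/\db$. So at a fixed point the character of the logarithmic tangent
space is
\begin{equation}\label{tang}
[T\lis]+r+(1-z^k)\,[T(\check G/\check B)].
\end{equation}

We claim that $H^i(Y,\cF)=0$ for $i\ne r$. Put $\cF'=\cF^\vee\otimes\omega_Y$.
By Grothendieck duality over $\lis$, it suffices to show that the
$\cc[\lis]$ module $H^i(Y,\cF')$ is supported in codimension at least $i$.
For this we show that it vanishes at the image of a point of $\lit$ with
stabilizer $W_L$, whenever $i>r-\dim\liz_L$. Let $\lis'$ be the part of the
Kostant slice of the dual Levi subalgebra where $\delta_G/\delta_L\neq0$. It
is \'etale over $\lis$, and its inclusion in $\dg$ is \'etale locally
conjugate to the map to $\lis$. So we may replace $Y$ by the variety $Y'$
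defined in the same way over $\lis'$.

The connected center $A$ of the dual Levi subgroup of $\tilde G$ acts on
$Y'$ over $\lis'$, with finite general stabilizer, and $\dim A=\dim\liz_L$.
Take a one parameter subgroup of $A$ and an open subset $Z$ of a component
of its fixed locus. Let $Z^+$ be the set of points flowing to $Z$ as
$z\to\infty$, and let $\mathcal N$ be its normal bundle, which has positive
weights on $Z$. As in \cite{Te2}, \S2, the weights of
$H^*_{Z^+}(\cF')$ are at least the smallest weight of
$\cF'\otimes\det\mathcal N$ on $Z$. By (\ref{tang}) with $k=0$, all weights
of $\Omega$ on $Z$ are zero. So $\cF'$ has weight $-\sum(1-\xi_i)w_i$, where
$w_i$ is the weight of $\cO(D_i)$. Since $D$ has normal crossings, the
positive $w_i$ occur, with multiplicity, among the weights of $\mathcal N$.
As $0<\xi_i\le1$, the weight of $\cF'\otimes\det\mathcal N$ is nonnegative,
and it is positive if $\mathcal N\neq0$.

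Apply this to the Bia{\l}ynicki-Birula decomposition of each one parameter
subgroup. We find that all weights on $H^*(Y',\cF')$ are nonnegative, so $A$
acts trivially. Next apply it to the Kirwan--Ness strata of a generic
linearization, for which the semistable locus is nonempty and equal to the
stable locus. The unstable strata contribute no invariants. So
$H^*(Y',\cF')$ is the cohomology of a coherent sheaf on the quotient, which
is projective over $\lis'$ with fibers of dimension at most $r-\dim A$. This
proves the claim.

The Poincar\'e series of $H^r(Y,\cF)$ is now given by the Lefschetz formula
\cite{Tho} for the action defining (\ref{deg}). The fixed points are
$(\mathsf f,w_0w_I\check B)$. There the flag variety has the weights
$\rho(w_I\alpha^\vee)$, $\alpha\in\Phi^+$. These are the heights of the
positive coroots, with the signs changed on $\Phi_I$. Kostant's identity
$$(1-z)\sum_{\alpha\in\Phi_I^+}z^{\rho(\alpha^\vee)}=\sum_{k=1}^r(z-z^{m_k}),$$
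used for $G$ and for $L_I$, turns (\ref{tang}) into
$\sum_k(z^{m_k}+z^{1-m_k})$, with $m_k$ the degrees for $L_I$. The point lies
on $D_j$ exactly for $j\notin I$, with normal weight
$n_j=1+\rho(w_I\alpha_j^\vee)=(2\rho-2\rho_I)(\alpha_j^\vee)$. In the ordinary
tangent space these weights replace the $r-|I|$ zero weights. So the point
contributes
$$t^{n_G+r}\,
\frac{\prod_k(1+t^{2m_k-1})^g(1+t^{1-2m_k})^g}
{\prod_k(1-t^{2m_k})\prod_{m_k>1}(1-t^{2-2m_k})}
\prod_{j\notin I}\frac{t^{2n_j\xi_j}}{1-t^{2n_j}}.$$
This is $(-1)^r$ times the term indexed by $I$ in Proposition \ref{lr} for
$L_K=G$, $w=1$, $\gamma=1$. The dimensions therefore agree in every degree.

\begin{proposition}\label{aff}
We have $H^i(Y,\cF)=0$ for $i\neq r$, and $\Xi$ identifies the quotient
$H^r(Y,\cF)$ of $H^r_{id}(\cF)$ with the quotient $S_G$ of $R$.
\end{proposition}

\section{Compactification and the structure theorem}
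In this section we extend $\lit\times_{\lic_G}Y$ over a compactification of
$\lit$, and show that passing to the extension replaces equivariant
cohomology by intersection cohomology.

For a Levi subgroup $L$, let $\cJ_L\to\lic_L$ be the group scheme of
centralizers along the Kostant slice of the dual Levi subgroup of $\check G$.
With $\lambda$ as in \S5, let $\Gamma_n\subset\cc[\cJ_L]$ consist of the
functions $\sum c_\kappa(u)y^\kappa$ with all $\kappa$ in the convex hull of
$W(n\lambda)$. Put
$$Y_L=\mathrm{Proj}\bigoplus_{n\ge0}\Gamma_n.$$
Every component of $D$ dominates $\lis$, so poles can be measured on the
toric fibers. Hence $\Gamma_n=H^0(Y,\cO(n\lambda))$ for $L=G$, and $Y_G=Y$.

The varieties $Y_L$ have two properties. First, let $L\subset M$. Where
$\delta_M/\delta_L\ne0$, the map $\lic_L\to\lic_M$ is \'etale and $\cJ_L$ is
the pullback of $\cJ_M$. So there $Y_L$ is the pullback of $Y_M$. Second,
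adding a central element does not change a centralizer. So translations by
$\liz_L$ act on $Y_L$, fixing $y$, and
$$Y_L=\liz_L\times Y'_L\quad\text{over}\quad\lic_L=\liz_L\times\lic'_L,
\qquad\lic_L'=\liz_L^\perp/W_L.$$
The translates of $\lic_L^\circ=\{\delta_G/\delta_L\ne0\}$ cover $\lic_L$.
Therefore $Y_L$ is smooth, it is flat and projective over $\lic_L$, and its
boundary has normal crossings. It carries translation equivariant bundles
$\Omega$, $\cL$, $\cF$, described in terms of the boundary as before, and
$H^i(Y_L,\cF)=0$ for $i\neq r$.

Let $\tilde R_L$ be the free algebra (A) for $L$, with the $f_k$ for $m_k=1$
included as indeterminates. Setting these to zero gives a surjection
$\tilde R_L\to S_L$. The residue formula defines a bijection $\Xi_L$ from
local cohomology on $\cJ_L$ to $\tilde R_L$, commuting with translations. It
satisfies (\ref{torus}) with $\delta_L$ in place of $\delta_G$, so
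$\Xi=e_L\Xi_L$ over $\lic_L^\circ$. By Proposition \ref{aff} and
(\ref{loc}), the maps from $\tilde R_L$ to $H^r(Y_L,\cF)$ and to $S_L$ are
surjective with the same kernel over $\lic_L^\circ$. By translation, the same
holds everywhere. We obtain isomorphisms
\begin{equation}\label{levi}
e_L\Xi_L:H^r(Y_L,\cF)\cong e_LS_L,\qquad H^r(Y'_L,\cF)\cong e_LS'_L,
\end{equation}
under which pullback from $Y_M$ to $Y_L$ becomes restriction.

Let $\bar\lit$ be a log resolution of the closure of $\lit$ in
$\prod_{\alpha\in\Phi}\pp^1$, chosen to be an isomorphism over $\lit$ and
equivariant for translations, scalings and $W$. Let
$F=\bar\lit\setminus\lit$ be the reduced boundary. By translation, the open
set where the roots of $L$ are finite is a product
$$\liz_L^\perp\times\bar\liz_L,\qquad
\bar\liz_L=\{\alpha=0\text{ for all }\alpha\in\Phi_L\}.$$
So $\bar\liz_L$ is a smooth projective compactification of $\liz_L$ with
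normal crossing boundary. Let $U_L$ be the part of this product where the
other roots are nonzero. The $U_L$ cover $\bar\lit$, since the roots which
are finite at a given point are those of a Levi subgroup. Also
$U_L\cap U_M\subset U_{L\cap M}$ and $U_G=\lit$. Define
$$\hat Y|_{U_L}=U_L\times_{\lic'_L}Y'_L.$$
For $L\subset M$, the identification of $Y_L$ with the pullback of $Y_M$
commutes with $\liz_M$, so it identifies the two pieces over $U_L\cap U_M$.
All these identifications are the identity in the coordinates $(u,y)$, so
they satisfy the cocycle condition. The bundles $\Omega$, $\cL$, the
relatively ample bundles $\cO(1)$ and the symplectic form glue as well. We
obtain a projective variety $\hat Y\to\bar\lit$ with an action of
$W\times\cc^*$. We write $F$ also for the pullback of $F$ to $\hat Y$.

By flat base change, the only nonzero direct image of $\cF$ on $\bar\lit$ is
the $r$th. Call it $\cS$. By (\ref{levi}),
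$$\cS|_{U_M}=\cO_{U_M}\otimes_{\cc[\lic'_M]}e_MS'_M,$$
and the transition maps are given by restriction. By (\ref{loc}), the
filtrations of \S3 glue to a finite $W$ invariant filtration of $\cS$.
Compare $\gr\cS$ with
$$\cB=\bigoplus_LIH^*(X_L)\otimes e_L\cO_{\bar\liz_L}.$$
The subvariety $\bar\liz_L$ meets $U_M$ only if $L\subset M$, and then it is
$(\liz_L\cap\liz_M^\perp)\times\bar\liz_M$ in the above product. So the
translation invariant part of Proposition \ref{can} defines a map
$\gr\cS\to\cB$ over $U_M$, which is an isomorphism on $W_M$ invariants. These
maps agree over $\lit$, and hence on all overlaps, because $\cB$ has no
sections supported on $F$. The kernel and cokernel of the resulting $W$
equivariant map have no $W$ invariant local sections, since they have no
$W_M$ invariant ones over $U_M$. The same is true after twisting by $-F$.
Therefore
$$H^i(\bar\lit,\gr\cS(-F))^W\cong
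\Bigl(\bigoplus_LIH^*(X_L)\otimes e_LH^i(\bar\liz_L,\cO(-F))\Bigr)^W.$$

By Deligne's mixed Hodge theory, $H^i(\bar\liz_L,\cO(-F))$ is the zeroth
graded piece of the Hodge filtration on $H^i_c(\liz_L)$. It vanishes for all
$i$ when $\liz_L\neq0$. Only the term $L=G$ remains. Thus
$H^i(\bar\lit,\cS(-F))^W$ is zero for $i>0$, and for $i=0$ it has the
dimension of $IH^*(X)$.

Restriction to $\lit$ embeds this space of sections in
$\Gamma(\lit,\cS)^W=S_G$. Let $x$ be in the image and let $M$ be maximal.
Then $\bar\liz_M=\pp^1$, and $U_M$ contains $\liz_M^\perp\times\{\infty\}$.
So $x|_{\mathcal M_M}/e_M$ vanishes at infinity along $\liz_M$, which means
that $x|_{\mathcal M_M}$ has degree less than $h_M$. By Theorem \ref{trunc},
$x\in IH^*(X)$. Comparing dimensions, the image is all of $IH^*(X)$.

Finally, apply (\ref{howe}) to the symplectic bundle $\Omega$. The symplectic
form has weight one, so the grading $2i-k$ in (\ref{deg}) preserves it and
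passes to each $\Omega_\beta$. We grade $E_\beta$ by $2i-k+r$. By its
definition, $\Xi$ sends forms of degree $k_l$ in the $l$th factor to classes
of weight $k_l-r$ for the $l$th factor of the maximal torus of $Sp_{2g}$. So
the action in (\ref{howe}) and the action on $IH^*(X)$ have the same graded
character. We have proved our main result.

\begin{theorem}\label{main}
The projective variety $\hat Y$, the divisor $F$ and the symplectic bundle
$\Omega$ are constructed from the root system alone, and $\cL$ from the root
system and $c$. For every $g\ge2$,
$$H^i\bigl(\hat Y,(\wedge^*\Omega)^{\otimes g}\otimes\cL(-F)\bigr)^W\cong
\begin{cases}IH^*(X)&i=r,\\0&i\ne r,\end{cases}$$
the isomorphism being induced by $\Xi$. As a graded module over the mapping
class group,
$$IH^{*+n_G}(X)\cong\bigoplus_{g\ge\ell_1\ge\cdots\ge\ell_r\ge0}
Prim_\ell\otimes E_{g-\ell},$$
where $E_\beta=H^r(\hat Y,\Omega_\beta\otimes\cL(-F))^W$ has the Poincar\'e
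polynomial $P_\beta(t)$ of Theorem \ref{mult}.
\end{theorem}

\section{Examples}
We conclude by evaluating Theorem \ref{char} in some cases, with $\gamma=1$.

First let $t\to-1$. If exactly $a$ of the $\zeta_k$ equal $1$, then $A_I(w)$
vanishes to order $2ga$. Each orbit $O$ accounts for a $w$ fixed linear
generator, so $C_{I,K}(w)$ has a pole of order at most $2a$. Only terms with
$a=0$ survive. These have $K=I=\emptyset$, since for $I\ne\emptyset$ the
inner product on $\liz_I^\perp$ is a fixed generator.

\begin{proposition}\label{euler}
The intersection Euler characteristic of $X$ is zero if $c$ is nontrivial.
For trivial $c$ it equals
$$\frac1{|W|}\sum_{w\in W}\mob_w(T)\det(w)^{g-1}\det(1-w)^{2g-1}.$$
\end{proposition}

For $SU(n)$ only the $n$-cycles contribute, and the Levi subgroups stable
under one of them form the lattice of divisors of $n$. The value is
$(-1)^{(n-1)(g-1)}\mu(n)n^{2g-2}$, where $\mu$ is the classical M\"obius
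function.

Now take $c$ trivial and put
$$Q_m=\frac{(1+t^{2m-1})^{2g}}{(1-t^{2m-2})(1-t^{2m})},\qquad
T_\zeta=\frac{(1+\zeta t)^{2g}}{1-\zeta t^2},\qquad
S=Q_2-\frac{t^{2g+2}T_1}{1-t^4}.$$
For $SU(2)$, Theorem \ref{char} gives
$S-\frac12t^{2g-2}(T_1-(-1)^gT_{-1})$, which is the formula of
\cite{kir,kiem}.

For $Sp(2)$ and $G_2$ the Weyl group is dihedral of order $2h$, with $h=4$
and $h=6$. The number $\mob_w(T)$ is $h-1$ for $w=\pm1$, is $1$ for
reflections, and is $-1$ for the other rotations. The intersection
Poincar\'e polynomial is
\begin{align*}
Q_2Q_h&-t^{2(g-1)(h-1)}\Bigl\{Q_2T_1\Bigl(\frac{t^6}{1-t^6}+
\frac{t^{h+4}}{1-t^{h+4}}\Bigr)+S\,\bigl(T_1-(-1)^gT_{-1}\bigr)\Bigr\}\\
&+t^{2(g-1)h}\Bigl\{\frac{t^8T_1^2}{(1-t^4)^2}+
\frac{T_1^2+T_{-1}^2-(-1)^gT_1T_{-1}}2-
\frac1{2h}\sum_{\zeta^h=1}T_\zeta T_{\bar\zeta}\Bigr\}.
\end{align*}
In genus two the intersection Betti numbers, from degree zero to the middle
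degree, are
\begin{align*}
Sp(2):&\quad1,\,0,\,1,\,4,\,2,\,4,\,9,\,4,\,9,\,4,\,10;\\
G_2:&\quad1,\,0,\,1,\,4,\,2,\,4,\,8,\,8,\,9,\,12,\,16,\,12,\,17,\,12,\,18.
\end{align*}
Completing these lists by Poincar\'e duality gives Euler characteristic $22$
in both cases, in agreement with Proposition \ref{euler}.

\end{document}
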